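\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\qed}{\hfill$\square$\par}
\newcommand{\bs}{\bigskip}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Hp}{\mathbb H_+}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\e}{\varepsilon}
\newcommand{\Jf}{J^{\rm f}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\sect}[1]{\bs\bs\begin{center}{\bf #1}\end{center}}
\newcommand{\stm}[1]{\bs\noindent{\bf #1.}}
\newcommand{\pf}{\medskip{\bf Proof.} }

\begin{document}
\setlength{\baselineskip}{16pt}

\begin{center}
{\large\bf Analytic Subordination and Eigenvalue Rigidity\\
for Random Lifts of Graphs}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\sect{1. Introduction}

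Analytic subordination for sums of free random variables was found by
Voiculescu [19] and lifted to resolvents by Biane [7]. In [20] it was carried
over to freely Markovian triples and to unitaries which are free over a
subalgebra. It has since become a standard tool for computing limit
distributions of random matrices [6]. For Haar unitary and Wigner models,
equations of this kind also control the spectrum down to the scale of the
eigenvalue spacing [4], [11].

Much less is known at this scale for random permutation matrices, which are
asymptotically free as well [16]. The basic example is the random $N$-lift of a
finite weighted graph [1]. Its limit distribution $\mu$ is the density of
states of the universal covering tree, which is described by freeness with
amalgamation [13]. The new eigenvalues of the lift approach the support of $\mu$
[9], and [10] gives a polynomial rate for the norm. For {\it regular} graphs of
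fixed degree, the local laws of [5], [15] led to the rigidity theorem of Huang,
McKenzie and Yau [14], which gives the eigenvalue counting function up to an error
$N^{o(1)}$. We know of no comparable result for general base graphs.

We prove such a result for every base graph, with an error which is a power of the
logarithm. If the base has $v$ vertices, then with overwhelming probability
\[
\sup_{x\in\mathbb R}\ \big|\#\{\mbox{eigenvalues of the lift}\le x\}
-vN\mu((-\infty,x])\big|\ \le\ (\log N)^{144}
\]
(Theorem 5.3). The estimate is uniform in the weights. Nothing is assumed about
$\mu$, so edges, cusps, gaps and atoms are all included. The same bound holds
for random regular graphs, where it improves on the counting estimate from [14], and for
the free convolution of two circulant matrices by a random permutation
(Corollary 5.4). The exponent is certainly not the best one, but one logarithm
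is necessary. Unlike [14], we do not locate the extreme eigenvalues. Nor do we
treat polynomials in which one permutation carries a matrix coefficient of
rank greater than one.

The proof reveals the edges one at a time and closes the unrevealed ones with
a fixed value of the subordination function. The argument of the determinant
is then nearly a martingale, and no stability estimate for the subordination
equations is needed. Closing a graph with the Green function of the tree is a
device of [5], [15]. Martingales along a free evolution are used in [18]. The
determinant identities of Section 3 are relatives of the Ihara--Bass formulas
in [2], [3].

\sect{2. Notation and Preliminaries}

Let $M$ be a von Neumann algebra with a faithful normal finite trace $\Tr$. On
matrices, $\Tr$ is the unnormalized trace. The rank of an element is the trace
of its support, and $\|\cdot\|_1$, $\|\cdot\|_2$ are the trace and
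Hilbert--Schmidt norms. As in [20], $\Hp(M)$ consists of the elements with
positive invertible imaginary part and $\D(M)$ is the open unit ball. With
principal logarithms, put
\[
\Arg x=\im\Tr\log x\quad(x\in\Hp(M)),\qquad
\Theta(K)=\im\Tr\log(1-K)\quad(K\in\D(M)).
\]
For a matrix $K$ of norm one, let $\Theta(K)=\lim_{u\uparrow1}\Theta(uK)$. Along
a smooth path the derivative of $\Tr\log x$ is $\Tr(x^{-1}\dot x)$, an
expression which is additive under products. Given a projection $q$, we write
elements in block form, the index $0$ referring to $q$ and the index $1$ to $1-q$.

\stm{2.1 \ Lemma} {\it Let $x\in\Hp(M)$, and let $K,\tilde K$ be elements of
$\D(M)$ or contractive matrices.

{\rm(i)} $0\le\Arg x\le\pi\Tr1$ and
$\Arg x=\Arg x_{00}+\Arg(x_{11}-x_{10}x_{00}^{-1}x_{01})$.

{\rm(ii)} If $1-K_{00}$ is invertible, then
$K'=K_{11}+K_{10}(1-K_{00})^{-1}K_{01}$ is a contraction and
$\Theta(K)=\Theta(K_{00})+\Theta(K')$.

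{\rm(iii)} $|\Theta(K)-\Theta(K_{00})|\le\frac\pi2\Tr(1-q)$ and
$|\Theta(K)-\Theta(\tilde K)|\le\pi\rk(K-\tilde K)$.}

\pf (i) The bounds follow from
$\log x=\int_0^\infty((1+t)^{-1}-(x+t)^{-1})\,dt$ and
$\log(-x^{-1})=i\pi-\log x$. For the identity, multiply the off-diagonal
blocks by $t\in[0,1]$. The two sides agree at $t=0$, and the block triangular
factorization shows that their derivatives agree.

(ii) With $V=\binom{(1-K_{00})^{-1}K_{01}}{1}$ we have
$1-K'^*K'=V^*(1-K^*K)V$, so $K'$ is a contraction. For $\|K\|<1$ the identity is
(i) for $i(1-K)$. By continuity it holds for matrices with $1-K$ invertible.
In general, apply it to $K_u=K(q+u(1-q))$, $u<1$, for which $K_u'=uK'$. The
space $\ker(1-K)$ reduces $K$, and the compression of $1-q$ to it is positive
definite. By first order perturbation theory, those eigenvalues of $1-K_u$ which
tend to $0$ as $u\uparrow1$ have arguments tending to $0$. Hence
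$\Theta(K_u)\to\Theta(K)$.

(iii) We may assume $K,\tilde K\in\D(M)$. The first inequality follows from (i)
and (ii). For the second, let $q$ project onto $\ker(K-\tilde K)$. \qed

\bs
We shall use Freedman's inequality [12]. A real martingale starting at $0$, with
increments bounded by $b$ and total conditional variance at most $V$, ever
exceeds $t$ with probability at most $\exp(-t^2/(2V+2bt/3))$.

Let $I$ be a set of $m$ indices with an involution $j\mapsto\bar j$. Let $U_j$
be $N\times N$ random permutation matrices with $U_{\bar j}=U_j^*$, independent
for different orbits. If $\bar j\ne j$, then $U_j$ is uniformly distributed. If
$\bar j=j$, then $N$ is even and $U_j$ is a uniformly distributed perfect
matching. Let $u_j$ be the generators of the group
$\mathbb G=\langle u_j\mid u_ju_{\bar j}=1\rangle$, viewed in the tracial free
product $(M_N*L(\mathbb G),\tau)$. Put
\[
J=\sum_je_{j\bar j}\otimes U_j,\qquad \Jf=\sum_je_{j\bar j}\otimes u_j .
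\]
Both are symmetries. On $M_m\otimes(M_N*L(\mathbb G))$ we use the trace
$N\Tr\otimes\tau$, which extends that of $M_m\otimes M_N$. Let $B=\C^I\otimes1$
be the diagonal subalgebra. The symmetries $J$ and $\Jf$ have the same joint
distribution with $B$. The algebra of circulant $N\times N$ matrices is denoted
by $\cC_N$.

Throughout, $N$ is large and $\ell=\log N$. Constants, written $C$ or implied
by $O(\cdot)$, depend only on $m$ and, in Section 5, on the number of vertices of
the base or on the degree. An event has {\it overwhelming probability} if its
complement has probability at most $C\exp(-\ell^2/C)$.

\sect{3. Analytic Subordination}

Our point of departure is [20, Theorem 3.6]. If a unitary $S$ and a strict
contraction $K$ are free over $B$, then the conditional expectation of
$(S-K)^{-1}$ onto $W^*(B,S)$ has the form $(S-\beta)^{-1}$ with $\beta\in\D(B)$.
We shall choose coordinates in which $\beta$ is the common diagonal of $S$ and
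$K$, even after a part of $K$ of small rank has been removed. In these
coordinates the relation can be integrated, and we verify the integrated form
directly.

For $\omega\in\Hp(B)$, $\eta=\im\omega$ and $\im x\ge0$, let
\[
\phi(x)=1-2i\eta^{1/2}(x+\omega)^{-1}\eta^{1/2}.
\]
Then $1-\phi(x)^*\phi(x)=4\eta^{1/2}(x^*+\omega^*)^{-1}(\im x)(x+\omega)^{-1}\eta^{1/2}$.
So $\phi$ maps $\Hp$ into $\D$ and selfadjoint elements to unitaries. Put
$S=\phi(-J)$ and $S^{\rm f}=\phi(-\Jf)$. Inverting $2\times2$ matrices gives
\[
S=\beta+\beta'J,\qquad S^{\rm f}=\beta+\beta'\Jf ,
\]
where $\beta,\beta'\in B$, $\beta'$ is invertible, and
\[
\beta_j=\psi_j(-1/\omega_{\bar j}),\qquad
\psi_j(z)=\frac{z+\omega_j^*}{z+\omega_j}.
\]
On the two coordinates exchanged by an edge of $J$, the operator $S$ is a
$2\times2$ unitary with nonzero off-diagonal entries. Multiplication on the left and
right by diagonal unitaries brings it to the form
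\begin{equation}\label{normal}
\begin{pmatrix}c&i\sigma\\ i\sigma&c\end{pmatrix},\qquad
c\ge0,\quad\sigma>0,\quad c^2+\sigma^2=1 .
\end{equation}
The corresponding eigenvalues of $1-S^*\beta$ are $\sigma^2\pm ic\sigma$.
Therefore $\Theta(S^*\beta)=0$.

\stm{3.1 \ Proposition} {\it Let $a\in\Hp(M_m\otimes\cC_N)$ and let $p\in\cC_N$
be a projection. There is $\omega\in\Hp(B)$ such that
$K=\phi(a)(1-1\otimes p)$ has the same diagonal entries as $\beta$.}

\pf The Fourier transform turns $a$ into a direct sum of $N$ matrices
$a_t\in M_m$, with $\im a_t\ge\epsilon>0$. We have $\phi(a_t)_{jj}=\psi_j(z_{t,j})$,
where $z_{t,j}$ is the Schur complement at $j$ of $a_t+\omega-\omega_je_{jj}$.
Thus $\im z_{t,j}\ge\epsilon$ and $|z_{t,j}|\le\|a\|+\|a\|^2/\epsilon$ for every
$\omega$. Choose a closed hyperbolic disc $\Omega$ with center $i$ which contains
all numbers satisfying these two inequalities. It is invariant under $z\mapsto-1/z$
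and $z\mapsto-z^*$.

Let $\omega\in\Omega^I$. The diagonal entries of $K$ in the block $j$ all
equal the same average of $N$ numbers, each of which is $\psi_j(z_{t,j})$ or
$0=\psi_j(-\omega_j^*)$. Since $\psi_j(\Omega)$ is a Euclidean disc, this average is
$\psi_j(z_j)$, where $z_j\in\Omega$ depends continuously on $\omega$. By Brouwer's
theorem, the map $\omega\mapsto(-1/z_{\bar j})_j$ has a fixed point in $\Omega^I$.
At that point $\psi_j(z_j)=\beta_j$. \qed

\stm{3.2 \ Proposition} {\it With $\omega$ and $K$ as in Proposition 3.1,}
\[
|\Arg(a+J)-\Arg(a+\Jf)-\Theta(S^*K)|\le2\pi m\rk p .
\]

\pf We have
$\phi(a)-S=2i\eta^{1/2}(\omega-J)^{-1}(a+J)(a+\omega)^{-1}\eta^{1/2}$ and
$\phi(-\omega^*)=0$. Differentiating along the segment from $-\omega^*$ to $a$
gives
\[
\Theta(S^*\phi(a))=\Arg(a+J)-\Arg(a+\omega)-\Arg(J-\omega^*)+\Arg(2i\eta).
\]
The same holds for $\Jf$, with the same last three terms. By Lemma 2.1(iii), it
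remains to prove $\Theta(S^{{\rm f}*}K)=0$.

Let $K_z=\beta+z(K-\beta)$, a strict contraction for $z$ near $[0,1]$. Then
\[
1-S^{{\rm f}*}K_z=(1-S^{{\rm f}*}\beta)(1-z\Jf X),\qquad X=\beta'^{-1}(K-\beta).
\]
For $l\ge1$, $\Tr(\Jf X)^l$ is a sum of traces of words
$u_{j_1}x_1u_{j_2}x_2\cdots u_{j_l}x_l$ with $x_t\in M_N$. If $j_{t+1}=\bar j_t$,
then $x_t$ is a diagonal block of $X$ and has trace $0$. Split every $x_t$ into
its scalar and centered parts. We obtain alternating products of centered
matrices and nontrivial reduced words in $\mathbb G$, and these have trace $0$. So
the holomorphic function $\Tr\log(1-S^{{\rm f}*}K_z)$ is constant near $z=0$, and hence
on $[0,1]$. Its imaginary part at $z=0$ is $\Theta(S^*\beta)=0$. \qed

\sect{4. Exposure of the Edges}

In this section the involution of $I$ has no fixed points. The set $E$ of
{\it sites} is the disjoint union of sets $E_k$, $k\in I$, of sizes
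$n_k=n_{\bar k}\in[N/2,N]$. The symmetry $J$ of $\C^E$ is given by independent
uniformly distributed bijections between $E_k$ and $E_{\bar k}$. Let $1_k$ be the
indicator of $E_k$ and $P_k$ the projection onto $\C^{E_k}$. Let
$S=c+i\sigma J$, where $c,\sigma$ are diagonal, constant on each
$E_k\cup E_{\bar k}$, and satisfy the conditions in (\ref{normal}). We write
$\sigma_x=\sigma_k$ and $n_x=n_k$ for $x\in E_k$, and we fix
\[
\rho=\ell^{102},\qquad L=\ell^{41},\qquad r=L\rho,\qquad\e=\ell^{-40}.
\]
We are given a deterministic contraction $K$ and a matrix $D$ such that
\begin{equation}\label{hyp}
K_{xx}=c_x,\quad 0\le D\le1-K^*K,\quad \rk D\le5m^2r,\quad \Tr P_kD\ge mr .
\end{equation}
Our aim is to show that $\Theta(S^*K)$ is small.

We shall reveal $J$ one edge at a time, replacing $E,K,D$ by smaller objects
which keep the same names. They depend only on what has been revealed. The second
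and third conditions in (\ref{hyp}) will persist. Put
\[
T=K-c,\quad A=-i\sigma^{-1/2}T\sigma^{-1/2},\quad \alpha_x=A_{xx},\quad
Q=\sum_x|\alpha_x|^2,\quad w_x=1+\frac{2|\alpha_x|}{\sigma_x}.
\]
The diagonal entries of $K^*K+D\le1$ and $KK^*\le1$ give
\begin{equation}\label{ward}
D_{xx}+\sum_y|T_{yx}|^2\le\sigma_x^2w_x,\qquad \sum_y|T_{xy}|^2\le\sigma_x^2w_x .
\end{equation}
In particular $n_k\sigma_k^2\ge mr$ at the start. By the Cauchy--Schwarz
inequality,
\begin{equation}\label{sq}
0\le u_x\le\sigma_x^2w_x\quad\Longrightarrow\quad
\sum_xu_x^2/\sigma_x^2\le2\sum_xu_x+4Q .
\end{equation}
We also follow the quantities
\[
\delta_k=\Tr P_kT,\qquad F_k=\Tr P_kZ,\qquad\mbox{where}\quad Z=D-T^*\Lambda T,\quad
\Lambda=\sum_k\frac r{n_k\sigma_k^2}P_k ,
\]
and
\[
q_x=\sum_y\frac{|A_{xy}|^2}{\sqrt{n_y}},\qquad
\tilde q_x=\sum_y\frac{|A_{yx}|^2}{\sqrt{n_y}},\qquad
W=\sum_x(q_x^2+\tilde q_x^2).
\]
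The inequalities (\ref{ward}) are useful while the numbers $n_k\sigma_k^2$ are large.
The role of $F$ is to show that $W$ has become small by the time they cease to be so.

\bs\noindent{\it Centering.} Let $\Pi$ project onto the orthogonal complement of
the vectors $1_k$. Centering replaces $K$ by $\Pi K\Pi+S(1-\Pi)$ and $D$ by
$\Pi D\Pi$. The result does not depend on $J$, and
\begin{equation}\label{perron}
A1_k=A^*1_k=1_{\bar k}\qquad(k\in I).
\end{equation}
The change in $K$ is $-(K-S)(1-\Pi)-(1-\Pi)(K-S)\Pi$, which has rank at most
$2m$. We center once at the start. This changes the diagonal of $K$ by
$O(N^{-1/2})$ in Euclidean norm. Before centering, $Q=0$, $\delta=0$ and,
by (\ref{hyp}) and (\ref{ward}), $F_k\ge0$. So afterwards
\begin{equation}\label{init}
Q\le1,\qquad|\delta_k|\le C,\qquad F_k\ge-C .
\end{equation}

\noindent{\it Steps.} In a step we choose $j\in I$ and $e\in E_j$, reveal the partner
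$f\in E_{\bar j}$ of $e$, and remove both sites. We write $n=n_j$,
$s=\sigma_j$, $E_*=E_j\cup E_{\bar j}$ and $P_*=P_j+P_{\bar j}$. The block index $0$
refers to $\{e,f\}$, we put $\xi=A_{00}$, and primes denote values after the step.
There are two kinds of steps.

{\it Cutting} replaces $K,D$ by $K_{11},D_{11}$ and then centers. By Lemma 2.1(iii)
it changes $\Theta(S^*K)$ by $O(1)$.

{\it Gluing} is used only when $\|\xi\|\le\ell^{-2}$. Let
\begin{equation}\label{R}
R=(J_{00}-\xi)^{-1}=\frac1{\det(1-J_{00}\xi)}
\begin{pmatrix}\alpha_f&1-A_{ef}\\1-A_{fe}&\alpha_e\end{pmatrix},
\end{equation}
let $X=(S_{00}-K_{00})^{-1}K_{01}=(is)^{-1}RT_{01}$, and let $V=\binom X1$. We set
$K'=K_{11}+K_{10}X$ and $D'=V^*DV$. Then
\begin{equation}\label{glue}
KV=\binom{S_{00}X}{K'},\qquad A'=(A+Y)_{11},\qquad\mbox{where}\quad
Y=A_{\cdot0}RA_{0\cdot}.
\end{equation}
In particular $1-K'^*K'=V^*(1-K^*K)V\ge D'$. Condition (\ref{perron}) says that $A-J$
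and its adjoint annihilate the $1_k$, and this passes to the Schur complement. We have
$1-S_{00}^*K_{00}=(1-S_{00}^*c)(1-J_{00}\xi)$ and $\Theta(S_{00}^*c)=0$. So Lemma
2.1(ii), together with continuity along the segment from $c$ to $K_{00}$, gives
\begin{equation}\label{theta}
\Theta(S^*K)=\Theta(S'^*K')+\im\log\det(1-J_{00}\xi).
\end{equation}

\noindent{\it The procedure.} In the {\it first stage} we take the pairs
$\{j,\bar j\}$ in turn and make steps as long as $(n_j-1)\sigma_j^2\ge\rho$. In the
{\it second stage} we take them in turn again and make steps as long as
$n_j-1\ge\rho$. Thus $n\ge\rho$ always, and the sum of $1/n$ over all steps is at
most $C\ell$. A state is {\it admissible} if
\[
Q\le\ell^4,\qquad\sum_k|\delta_k|\le\ell^{11}\ \mbox{ (first stage)},\qquad
W\le\e\ \mbox{ (second stage)}.
\]
We stop if an inadmissible state is reached. In the second stage, put
\[
\gamma_p=n^{-1/2}\sum_x(q_x|A_{xp}|^2+\tilde q_x|A_{px}|^2)\qquad(p\in E_*).
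\]
If some $\gamma_p$ exceeds $\e^{5/4}$, we take that site as $e$, exchanging $j$ and
$\bar j$ if necessary, and cut. This is a {\it forced} step. All other steps, in both stages, are {\it random}: $e$ is
chosen uniformly in $E_j$, and we glue on an event $G$ defined below and cut on its
complement. In a random step $e$ and $f$ are independent and uniform given the
past, and $\E$ denotes the average over them. Lemmas 4.1--4.5 concern a step
from an admissible state.

\stm{4.1 \ Lemma} {\it Let $h_x=\sum_{p\in E_*}(|A_{xp}|^2+|A_{px}|^2)$ and
$\iota_p=\sum_x|A_{xp}A_{px}|^2$.

{\rm(i)} In the first stage, $\E(w_e+w_f)^2\le C$ and, for every $k$,
$\|P_kT\|_2^2$ and $\|TP_k\|_2^2$ are at most $(1+\ell^{-2})n_k\sigma_k^2$.

{\rm(ii)} $\sum_xh_x^2\le Cn$, and in the second stage $\sum_xh_x^2\le2\e n$.
Moreover $\E\|\xi\|^2\le C\ell^4/n$, and $\E(\iota_e-1)_+$, $\E(\iota_f-1)_+$ are at most
$\ell^{-2}$.

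{\rm(iii)} A cut increases $Q$ by at most $\ell^{-70}$. In the second stage, the
centering in a cut increases $W$ by at most $C\e n^{-1/2}$.}

\pf (i) The mean of $(w_x-1)^2$ over $E_k$ is at most
$4Q/(n_k\sigma_k^2)\le4\ell^4/\rho$. Now use (\ref{ward}).

(ii) In the first stage, apply (\ref{sq}) to $u_x=\sum_{p\in E_*}|T_{xp}|^2$ and to
$u_x=\sum_{p\in E_*}|T_{px}|^2$. By (i) this gives
$\sum h_x^2\le C(ns^2+Q)/s^2\le Cn$. In the second stage,
$h_x\le\sqrt n(q_x+\tilde q_x)$. It follows that
$\E(|A_{ef}|^2+|A_{fe}|^2)\le n^{-2}\sum_{x\in E_*}h_x\le C/n$, while
$\E|\alpha_e|^2$ and $\E|\alpha_f|^2$ are at most $\ell^4/n$.

In the second stage $\E\iota_e\le n^{-1}\sum h_x^2\le2\e$. In the first stage,
(\ref{ward}) gives $|A_{ex}|^2\le(\sigma_x+2|\alpha_x|)/s$, and therefore
\[
\iota_e\le w_e+\frac2s\sum_x|A_{xe}|^2|\alpha_x| .
\]
Hence $\E(\iota_e-1)_+\le C(Q/ns^2)^{1/2}\le\ell^{-2}$. The same applies to $f$.

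(iii) By (\ref{perron}), centering adds to $A_{11}$ the matrix
\[
\frac1{n-1}\big(A_{1e}1_j^*+A_{1f}1_{\bar j}^*+1_jA_{e1}\Pi+1_{\bar j}A_{f1}\Pi\big),
\]
where $A_{1e}$ is a column and $A_{e1}$ a row. Its diagonal has Euclidean norm at most
$C(h_e+h_f)^{1/2}/n\le Cn^{-3/4}$, which gives the first assertion. In the weighted norm
defining $q_x$, its row $x$ has squared norm at most $Cq_x/n$, plus
$C(q_e+q_f)/n^2$ if $x\in E_*$. So in the norm $(\sum q_x^2)^{1/4}$ it has size at most
$C\e^{1/4}n^{-1/2}$. The same argument applies to $A^*$. \qed

\bs
For a function $\zeta$ of the past and of $(e,f)$, we write $\zeta=\cO(b)$ if
\[
|\zeta|\le Cb,\qquad|\E\zeta|\le Cb\ell^8/n,\qquad\E|\zeta|^2\le Cb^2\ell^{15}/n .
\]
For fixed $b$, Freedman's inequality shows that with overwhelming probability
\begin{equation}\label{sum}
\mbox{all partial sums of $\cO(b)$ terms over the random steps are }O(b\ell^9).
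\end{equation}

A {\it control of size} $b$ is a function $\chi\ge0$ of the past and of $(e,f)$ such that
either $\E\chi\le Cb\ell^8/n$ ({\it first kind}) or $\E\chi^2\le Cb^2\ell^8/n$
({\it second kind}). For example, $\|\xi\|$ is a control of the second kind and of size $1$.
A bounded number of further controls will be named below, none of them involving $G$. We
define $G$ as the event that $\|\xi\|\le\ell^{-2}$ and that none of these controls exceeds
its size. By Markov's inequality, $G^c$ has conditional probability at most $C\ell^8/n$.
This and the Cauchy--Schwarz inequality give three rules.

(a) $O(b)1_{G^c}=\cO(b)$.

(b) If $\chi$ is of the first kind, then $O(\chi)1_G=\cO(b)$.

(c) If $\chi$ is of the second kind and $|\zeta|\le C\chi$, then
$(\zeta+O(\chi\|\xi\|))1_G=\E\zeta+\cO(b)$.

\stm{4.2 \ Lemma} {\it Let $\Gamma$ be a matrix determined by the past, such that
\[
\|P_*\Gamma P_*\|_2\le Cb\sqrt n,\qquad
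|1_j^*\Gamma1_{\bar j}|+|1_{\bar j}^*\Gamma1_j|\le Cbn .
\]
Then $\chi=|\Gamma_{ef}|+|\Gamma_{fe}|+|\alpha_f\Gamma_{ee}|+|\alpha_e\Gamma_{ff}|$ is a
control of the second kind and of size $b$. If it is included in the definition of $G$, then
\[
1_G\Tr(R\Gamma_{00})=\frac1n\big(\E\alpha_f\cdot\Tr P_j\Gamma+
\E\alpha_e\cdot\Tr P_{\bar j}\Gamma\big)+\cO(b).
\]
If also $\|P_*\Gamma P_*\|_1\le Cb\sqrt n$, the whole right side is $\cO(b)$.}

\pf By independence, $\E\chi^2\le C(1+Q)\|P_*\Gamma P_*\|_2^2/n^2$. By (\ref{R}), on $G$,
\[
\Tr(R\Gamma_{00})=\Gamma_{ef}+\Gamma_{fe}+\alpha_f\Gamma_{ee}+\alpha_e\Gamma_{ff}
+O(\chi\|\xi\|).
\]
The first two terms have mean $O(b/n)$, so rule (c) gives the formula. For the last
assertion use $|\E\alpha_e|,|\E\alpha_f|\le\ell^2n^{-1/2}$. \qed

\bs
The control of Lemma 4.2 is included in the definition of $G$ each time the lemma is used.

\stm{4.3 \ Lemma} {\it In a random step of either stage, $Q'-Q\le\cO(\ell^{-6})$.}

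\pf Cuts are covered by Lemma 4.1(iii) and rule (a). On $G$, let $\alpha$ be the diagonal
matrix $(\alpha_x)$ and let $\Gamma=A\alpha^*A$. Since $Y_{00}=O(\|\xi\|^2)$, (\ref{glue}) gives
\[
Q'-Q\le-|\alpha_e|^2-|\alpha_f|^2+2\re\Tr(R\Gamma_{00})+\sum_x|Y_{xx}|^2+C\|\xi\|^3 .
\]
Put $\Sigma=\sum_x(|A_{xe}A_{fx}|^2+|A_{xf}A_{ex}|^2)$, so that
$\E\Sigma\le2n^{-2}\sum h_x^2\le C/n$. We have
\[
Y_{xx}=R_{ee}A_{xe}A_{ex}+R_{ff}A_{xf}A_{fx}+R_{ef}A_{xe}A_{fx}+R_{fe}A_{xf}A_{ex}.
\]
The products of the first two terms, summed over $x$, are $O(\Sigma)$. Hence
\[
\sum_x|Y_{xx}|^2\le(1+C\ell^{-2})(|\alpha_f|^2\iota_e+|\alpha_e|^2\iota_f)+C\ell^2\Sigma .
\]
Consequently $Q'-Q\le2\re\Tr(R\Gamma_{00})+C\chi$, where
\[
\chi=|\alpha_f|^2(\iota_e-1)_++|\alpha_e|^2(\iota_f-1)_++\ell^{-2}\|\xi\|^2+\ell^2\Sigma .
\]
By independence and Lemma 4.1(ii), $\E\chi\le C\ell^2/n$. So $\chi$ is a control of the
first kind and of size $\ell^{-6}$.

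To the linear term we apply Lemma 4.2 with $b=\ell^{-18}$. By (\ref{perron}),
$1_j^*\Gamma1_{\bar j}=1_{\bar j}^*\Gamma1_j=0$. Also
$\|P_*\Gamma P_*\|_1\le\sum_x|\alpha_x|h_x$. In the second stage this is at most
$C\ell^2\sqrt{\e n}=Cb\sqrt n$, and we are done.

In the first stage it is at most $C\ell^2\sqrt n$, while
$|\E\alpha_e|=|\delta_j|/(ns)\le\ell^{11}(n\rho)^{-1/2}$, and likewise for $f$. So the main term in
Lemma 4.2 is $O(b/n)$. It remains to bound the Hilbert--Schmidt norm of
\[
P_*\Gamma P_*=-s^{-1}P_*T\sigma^{-1}\alpha^*TP_* .
\]
By (\ref{ward}) and $\|T\|\le2$, the sites with $|\alpha_x|\le\sigma_x$ contribute at most
$C\sqrt Q$ to the norm of $T\sigma^{-1}\alpha^*T$. Each other site contributes a rank one
term of norm at most $3|\alpha_x|^2$. Thus
$\|P_*\Gamma P_*\|_2\le C\ell^4/s\le C\ell^4\sqrt{n/\rho}\le b\sqrt n$. \qed

\stm{4.4 \ Lemma} {\it In the first stage,
\[
\delta'=\mathcal P\delta+\cO(1),\qquad F'=\tilde{\mathcal P}F+\cO(r/\sqrt\rho).
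\]
The $m\times m$ matrices $\mathcal P,\tilde{\mathcal P}$ are determined by the past, equal
$1+O(1/n)$, and have absolute column sums at most $1+\ell^{-2}/n$. The entries of
$\tilde{\mathcal P}$ are nonnegative.}

\pf Every step changes $K$ and $D$, extended by zero, by matrices of bounded rank and
norm. We have $\Lambda\le L$, and the change in $\Lambda$ is $rP_*/(n(n-1)s^2)$. So
$\delta'-\delta=O(1)$ and $F'-F=O(L)$, and rule (a) covers the cuts.

On $G$, with $\Gamma=(is)^{-1}TP_kT$, we have
\[
\delta_k'-\delta_k=-\Tr(P_kT)_{00}+\Tr(R\Gamma_{00})+O(\|\xi\|^2).
\]
Lemma 4.2 applies with $b=1$, by Lemma 4.1(i) and (\ref{perron}). Rule (c), with
$\chi=\|\xi\|$, applies to the other two terms. Since $\E\alpha_e=\delta_j/(isn)$ and
$\E\alpha_f=\delta_{\bar j}/(isn)$, we get
\[
\delta_k'-\delta_k=-\frac1n\sum_{l\in\{j,\bar j\}}\delta_l
\Big(1_{k=l}+\frac{\Tr(P_{\bar l}TP_kT)}{ns^2}\Big)+\cO(1).
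\]
This has the required form, because
$\sum_k|\Tr(P_{\bar l}TP_kT)|\le\|P_{\bar l}T\|_2\|TP_{\bar l}\|_2\le(1+\ell^{-2})ns^2$.

Now let $b=r/\sqrt\rho=\sqrt{Lr}$. We have $\|Z\|\le CL$. The bound on the rank of $D$ and
Lemma 4.1(i) give $\|Z\|_1\le Cr$, so $\|Z\|_2\le Cb$. By (\ref{glue}),
$TV=\binom{isJ_{00}X}{T'}$, whence
\begin{equation}\label{Z}
Z'=V^*ZV+\frac rnX^*X-\frac r{n(n-1)s^2}\,T'^*P_*T' .
\end{equation}
Put $w=w_e+w_f$ and $\chi=(\|Z_{00}\|+r/n)w$. By (\ref{ward}), $\|Z_{00}\|\le CLs^2w$.
Distinguishing the cases $w\le4$ and $w>4$, we find
\[
\|Z_{00}\|w\le4\|Z_{00}\|+CL(|\alpha_e|^2+|\alpha_f|^2).
\]
Therefore $\E\chi^2\le C(b^2+L^2\ell^8+r^2/n)/n\le Cb^2/n$, and $\chi$ is a control of the second kind
and of size $b$. Further $\E|Z_{ef}|w\le C\|Z\|_2/n$, so $|Z_{ef}|w$ is a control of
the first kind and of size $b$.

Let $\varrho_p=s^{-2}\sum_{y\in E_k}|T_{py}|^2\le w_p$ for $p\in E_*$. Since
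$R=J_{00}+O(\|\xi\|)$, the $2\times2$ matrix $XP_kX^*$ has entries $O(w)$, and its diagonal is
$(\varrho_f,\varrho_e)+O(w\|\xi\|)$. Also
$\|P_*T'P_k\|_2^2=\|P_*TP_k\|_2^2+O(1)$. Take the trace of (\ref{Z}) against $P_k$. With
$\Gamma=(is)^{-1}TP_kZ$, we obtain on $G$
\begin{align*}
F_k'-F_k={}&-\Tr(P_kZ)_{00}+Z_{ee}\varrho_f+Z_{ff}\varrho_e
+\frac rn\big(\varrho_e+\varrho_f-\E(\varrho_e+\varrho_f)\big)\\
&+2\re\Tr(R\Gamma_{00})+O\big(\chi\|\xi\|+|Z_{ef}|w+L/n\big).
\end{align*}
Here $\|P_*\Gamma P_*\|_1\le s^{-1}\|P_*T\|_2\|Z\|_2\le Cb\sqrt n$. By (\ref{perron}),
$1_j^*\Gamma1_{\bar j}$ and $1_{\bar j}^*\Gamma1_j$ are $O(Ln)$. Lemma 4.2 and rules (b), (c) give
\[
F_k'-F_k=\frac1n\sum_{l\in\{j,\bar j\}}F_l
\Big(-1_{k=l}+\frac{\|P_{\bar l}TP_k\|_2^2}{ns^2}\Big)+\cO(b).
\]
The column sums are again bounded by Lemma 4.1(i). \qed

\stm{4.5 \ Lemma} {\it In the second stage let $b=\e^{5/4}$. A forced step has
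$W'-W\le-b/2$, and a random step has $W'-W\le\cO(b)$.}

\pf We treat $\sum q_x^2$. The other half of $W$ is obtained by passing to $A^*$, and the
controls named below are used for $A^*$ as well. Let
$|\cdot|$ be the weighted Hilbert norm on rows for which $q_x=|A_x|^2$. Let $|\cdot|'$ be
the corresponding seminorm after the step. Let $q_x^*$ be the part of $q_x$ coming from
columns in $E_*$, and put $t_x=n^{-1/2}(|A_{xe}|^2+|A_{xf}|^2)$. Then $t_x\le q_x$ and
$\E t_x=q_x^*/n$. Since $|A_x|'^2\le q_x+((n/(n-1))^{1/2}-1)q_x^*-t_x$, we have
\begin{equation}\label{del}
|A_x|'^4\le q_x^2+q_xq_x^*/n-q_xt_x+Cq_x^2/n^2 .
\end{equation}
Sum over $x$ and add the terms for $A^*$. Deleting $e,f$ and changing the
weights thus increases $W$ by at most
\[
\zeta+C\e/n^2,\qquad\zeta=\frac1n\sum_{p\in E_*}\gamma_p-\gamma_e-\gamma_f ,
\]
where $\sum_p\gamma_p\le\e$. In a forced step $\gamma_e>b$, and the assertion follows from
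Lemma 4.1(iii). In a random step $\E\zeta=0$, $|\zeta|\le2b$ and
$\E\zeta^2\le2b\e/n=2b^2\ell^{10}/n$. So $\zeta=\cO(b)$, and rule (a) covers the centering
in a cut.

It remains to estimate the effect of $Y$ on $G$. Write $|z|'^2=\langle\Delta z,z\rangle$. Then
$0\le\Delta\le2$ and
\[
\big|\,|A_x|'^2\Delta A_x-q_xA_x\big|\le Cq_x(\sqrt{t_x}+\sqrt{q_x}/n).
\]
Expanding the fourth power, we get, with $\kappa=\e^{1/4}$,
\[
|A_x+Y_x|'^4\le|A_x|'^4+4q_x\re\langle Y_x,A_x\rangle
+C\big(\kappa q_xt_x+q_x^2/n^2+\kappa^{-1}q_x|Y_x|^2+|Y_x|^4\big).
\]
By (\ref{R}) and $q_p\le\sqrt\e$, we have $|Y_x|^2\le Cv_x$ on $G$, where
\[
v_x=|A_{xe}|^2g_f+|A_{xf}|^2g_e,\qquad g_p=q_p+\sqrt\e\min(1,|\alpha_p|^2).
\]
The following bounds hold for $e$, and likewise for $f$:
\[
\E g_e\le C\sqrt{\e/n},\quad\E g_e^2\le C\e\ell^4/n,\quad
\E\sum_xq_x|A_{xe}|^2\le\e/\sqrt n,\quad\E\sum_x|A_{xe}|^4\le\e .
\]
So by independence $\sum_x(\kappa q_xt_x+q_x^2/n^2+\kappa^{-1}q_xv_x+v_x^2)$ has mean
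$O(b/n)$. It is a control of the first kind and of size $b$.

Finally, $\sum_xq_x\langle Y_x,A_x\rangle=\Tr(R\Gamma_{00})$ with $\Gamma=A\nu A^*qA$, where
$\nu$ and $q$ are the diagonal matrices $(n_x^{-1/2})$ and $(q_x)$. The positive matrix
$\nu^{1/2}A^*qA\nu^{1/2}$ has trace at most $\e$, and
$\|P_*A\nu^{1/2}\|_2^2=\sum_{x\in E_*}q_x\le\sqrt{2n\e}$. Hence
$\|P_*\Gamma P_*\|_1\le Cb\sqrt n$. By (\ref{perron}),
$1_{\bar j}^*\Gamma1_j=n^{-1/2}\sum_{x\in E_{\bar j}}q_x\le\sqrt\e\le bn$, and the same holds with
$j,\bar j$ exchanged. Lemma 4.2 shows that the linear term is $\cO(b)$. \qed

\stm{4.6 \ Proposition} {\it Under the hypotheses {\rm(\ref{hyp})},
$|\Theta(S^*K)|\le C\rho$ with overwhelming probability.}

\pf By (\ref{perron}), $\E A_{ef}=\E A_{fe}=1/n$. So rule (c) gives
\[
1_G\log\det(1-J_{00}\xi)=1_G(-A_{ef}-A_{fe}+O(\|\xi\|^2))=\cO(1).
\]
Also $1_{G^c}=\cO(1)$. We work on the event that (\ref{sum}) holds for these two sequences
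and for those in Lemmas 4.3--4.5. We first show that every state reached is admissible.

In the first stage $Q\le C\ell^3$, by (\ref{init}) and Lemma 4.3. Write the recursion for
$\delta$ as $\delta_{t+1}=\mathcal P_t\delta_t+\zeta_t$, and let $M_t=\sum_{u<t}\zeta_u$. Then
\[
\delta_{t+1}-M_{t+1}=\mathcal P_t(\delta_t-M_t)+(\mathcal P_t-1)M_t .
\]
Products of consecutive $\mathcal P_t$ have absolute column sums at most $2$, and
$\sum_t\|\mathcal P_t-1\|\le C\ell$. Hence $|\delta_k|\le C\ell^{10}$, and the first stage is
completed. The same argument, with the positivity of $\tilde{\mathcal P}$ and
(\ref{init}), gives
\[
F_k\ge-C\ell^{10}r/\sqrt\rho=-C\rho .
\]
At the end of this stage $\rho\le n_k\sigma_k^2<\rho+1$ for all $k$. Thus
$\Tr D\le\sum_x\sigma_x^2w_x\le C\rho$, and
\[
\frac r{\rho+1}\|T\|_2^2\le\Tr T^*\Lambda T=\Tr D-\sum_kF_k\le C\rho .
\]
With $u_x=\sum_y|T_{xy}|^2$ we have $q_x\le u_x/(\sigma_x\sqrt\rho)$, and similarly for
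$\tilde q_x$. So (\ref{sq}) gives
\[
W\le C(\|T\|_2^2+Q)/\rho\le C\ell^{-41}.
\]

In the second stage, Lemma 4.5 keeps $W\le C\ell^{-41}<\e$. Since $W\ge0$, the same lemma
bounds the number of forced steps by $C\ell^9$. By Lemmas 4.1(iii) and 4.3, $Q\le C\ell^3$
persists. So the second stage is completed too.

At most $m(\rho+1)$ sites remain, and the final value of $\Theta$ is $O(\rho)$ by Lemma
2.1(iii). The initial centering and each of the $O(\ell^9)$ cuts changed $\Theta$ by $O(1)$.
By (\ref{theta}), the gluing steps changed it by $O(\ell^9)$ altogether. \qed

\sect{5. Rigidity}

We return to the setting of Section 2.

\stm{5.1 \ Theorem} {\it For each $a\in\Hp(M_m\otimes\cC_N)$, with overwhelming probability,
\[
|\Arg(a+J)-\Arg(a+\Jf)|\le C\ell^{143}.
\]
The constants do not depend on $a$.}

\pf Choose a projection $p\in\cC_N$ of rank $\lceil4mr\rceil$, and take $\omega$ and $K$ from
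Proposition 3.1. The matrix $D=1\otimes p$ satisfies $D\le1-K^*K$, and its diagonal entries
are at least $4mr/N$.

A uniform perfect matching can be produced by first splitting the $N$ points at random into
two halves and then choosing a uniform bijection between them. For each $j=\bar j$ we
condition on the splitting and regard the halves as two new indices. There are now at most $2m$
indices. Multiply $S$ and $K$ on the left and right by the diagonal unitaries leading to
(\ref{normal}), and conjugate $D$ accordingly. This does not change $\Theta(S^*K)$, and the
hypotheses (\ref{hyp}) hold. Propositions 4.6 and 3.2 give the result. \qed

\bs
For a selfadjoint $H$, write $\mathcal N_H(x)=\Tr1_{(-\infty,x]}(H)$.

\stm{5.2 \ Proposition} {\it Let $H_0\in M_v\otimes\cC_N$ be selfadjoint and let
$b\in M_{v\times m}\otimes\cC_N$. Put $H=H_0+bJb^*$ and $H^{\rm f}=H_0+b\Jf b^*$. With
overwhelming probability,}
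\[
\sup_x|\mathcal N_H(x)-\mathcal N_{H^{\rm f}}(x)|\le C\ell^{143}.
\]

\pf Let $\im z>0$, $t>0$ and $a=it-b^*(z-H_0)^{-1}b$. Apply Lemma 2.1(i) to the two corners
of $\left(\begin{smallmatrix}z-H_0&b\\ b^*&J+it\end{smallmatrix}\right)$ to get
\[
\Arg(z-H_0-b(J+it)^{-1}b^*)=\Arg(a+J)+\Arg(z-H_0)-\Arg(J+it).
\]
The same holds for $\Jf$, with the same last two terms. As $t\downarrow0$, the left side tends to
$\Arg(z-H)$. For $z=x\pm u+iu^2$ and $u\downarrow0$, this in turn tends to
$\pi(vN-\mathcal N_H(x))$ and $\pi(vN-\mathcal N_H(x-))$ respectively. Since $J$ takes finitely
many values, we can choose $u$ and $t$ so that the errors are at most $1$ for all of them and for
$\Jf$. Theorem 5.1 then gives the estimate at any fixed $x$, and also for the left limits.

There are at most $vN$ points such that $\mathcal N_{H^{\rm f}}$ varies by at most $1$ on each
complementary open interval. A union bound over these points and monotonicity
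complete the proof. \qed

\bs
Consider a finite graph with $v$ vertices, loops and multiple edges being allowed. Let $I$ be its set
of directed edges, $\bar j$ the reverse of $j$, and $o(j)$ the origin of $j$. Given weights
$t_j\in\C$ with $t_{\bar j}=t_j^*$ and a real diagonal potential $V_0\in M_v$, the {\it random
$N$-lift} is
\[
H_N=V_0\otimes1+\sum_{j\in I}t_j\,e_{o(j)o(\bar j)}\otimes U_j .
\]
The same weights and potential define an operator on the universal cover. Its {\it density of
states} $\mu$ is the average of its spectral measures at $v$ vertices, one above each vertex of the
base.

\stm{5.3 \ Theorem} {\it For every finite base graph, with overwhelming probability,
\[
\sup_{x\in\mathbb R}|\mathcal N_{H_N}(x)-vN\mu((-\infty,x])|\le(\log N)^{144}.
\]
The constants in the probability estimate depend only on the numbers of vertices and edges, and not on the
weights or the potential.}

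\pf Choose scalars $b_j$ with $b_jb_{\bar j}^*=t_j$. Apply Proposition 5.2 to $H_0=V_0\otimes1$ and
$b=\sum_jb_je_{o(j)j}\otimes1$. The moments of $H^{\rm f}$ count the weighted closed walks in the base
whose words in $\mathbb G$ are trivial. These are the walks which lift to closed walks in the universal
cover. Hence $\mathcal N_{H^{\rm f}}(x)=vN\mu((-\infty,x])$. \qed

\bs
On this event the $k$-th eigenvalue lies between the quantiles of $\mu$ of orders
$(k\pm2\ell^{144})/(vN)$, whenever these are defined. Each gap in the support of $\mu$ contains at most
$2\ell^{144}$ eigenvalues. Integration by parts gives the local law
\[
\Big|\frac1{vN}\Tr(z-H_N)^{-1}-\int\frac{d\mu(x)}{z-x}\Big|\le\frac{\pi\ell^{144}}{vN\im z}
\]
for all $z$ in the upper half-plane simultaneously. The logarithm cannot be dispensed with. For a
single loop of weight $1$, the measure $\mu$ has no atoms, while the multiplicity of the eigenvalue $2$
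is the number of cycles of a random permutation, which is typically about $\log N$.

\stm{5.4 \ Corollary} {\it With overwhelming probability,
$\sup_x|\mathcal N_H(x)-N\mu((-\infty,x])|\le(\log N)^{144}$ in each of the following cases.

{\rm(i)} $H$ is the adjacency matrix of a uniformly distributed simple $d$-regular graph on $N$
vertices, with $d\ge3$ fixed and $dN$ even, and $\mu$ is the Kesten--McKay law.

{\rm(ii)} $H=X+UYU^*$, where $X,Y\in\cC_N$ are arbitrary selfadjoint matrices and $U$ is a uniformly
distributed permutation matrix, and $\mu=\mu_X\boxplus\mu_Y$.}

\pf (i) Take a single index $j=\bar j$ and matrices of size $dN$. Let $q\in\cC_{dN}$ be the projection
onto the vectors whose coordinates depend only on the residue modulo $N$. On the range of $q$, the operator
$d\,qJq$ is the adjacency matrix of the configuration model. In the corner defined by $q$, the distribution of
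$d\,q\Jf q$ is $(\frac12\delta_{-1}+\frac12\delta_1)^{\boxplus d}$ by the free compression formula of [17],
and this is the Kesten--McKay law. Apply Proposition 5.2 with $H_0=0$ and $b=\sqrt d\,q$. The configuration model is
simple with probability bounded away from $0$, and conditioned on this it is uniform [8].

(ii) Take two indices exchanged by the involution, and let $a=(z-X)\oplus(Y-it)^{-1}$. By Lemma 2.1(i),
\[
\Arg(a+J)=\Arg\big((Y-it)^{-1}\big)+\Arg(z+it-H).
\]
The same holds for $\Jf$, with $H$ replaced by $X+uYu^*$, where $u$ is a Haar unitary free from $M_N$.
This operator has distribution $\mu_X\boxplus\mu_Y$. We conclude from Theorem 5.1 as in the proof of
Proposition 5.2. \qed

\sect{References}
\begin{description}
\item{[1]} A.Amit and N.Linial, Random graph coverings I: general theory and graph connectivity,
{\it Combinatorica} {\bf 22} (2002), 1--18.
\item{[2]} N.Anantharaman, Some relations between the spectra of simple and non-backtracking random
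walks, arXiv:1703.03852.
\item{[3]} J.Banks, J.Breuer, J.Garza-Vargas, E.Seelig and B.Simon, A useful formula for periodic
Jacobi matrices on trees, {\it Proc. Natl. Acad. Sci. USA} {\bf 121} (2024).
\item{[4]} Z.Bao, L.Erd\H os and K.Schnelli, Convergence rate for spectral distribution of addition of
random matrices, {\it Adv. Math.} {\bf 319} (2017), 251--291.
\item{[5]} R.Bauerschmidt, J.Huang and H.-T.Yau, Local Kesten--McKay law for random regular graphs,
{\it Commun. Math. Phys.} {\bf 369} (2019), 523--636.
\item{[6]} S.T.Belinschi, T.Mai and R.Speicher, Analytic subordination theory of operator-valued free
additive convolution and the solution of a general random matrix problem,
{\it J. Reine Angew. Math.} {\bf 732} (2017), 21--53.
\item{[7]} P.Biane, Processes with free increments, {\it Math. Z.} {\bf 227} (1998), 143--174.
\item{[8]} B.Bollob\'as, A probabilistic proof of an asymptotic formula for the number of labelled
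regular graphs, {\it European J. Combin.} {\bf 1} (1980), 311--316.
\item{[9]} C.Bordenave and B.Collins, Eigenvalues of random lifts and polynomials of random permutation
matrices, {\it Ann. of Math.} {\bf 190} (2019), 811--875.
\item{[10]} C.-F.Chen, J.Garza-Vargas, J.A.Tropp and R.van Handel, A new approach to strong convergence,
arXiv:2405.16026.
\item{[11]} L.Erd\H os, T.Kr\"uger and Yu.Nemish, Local laws for polynomials of Wigner matrices,
{\it J. Funct. Anal.} {\bf 278} (2020), 108507.
\item{[12]} D.A.Freedman, On tail probabilities for martingales, {\it Ann. Probab.} {\bf 3} (1975),
100--118.
\item{[13]} J.Garza-Vargas and A.Kulkarni, Spectra of infinite graphs via freeness with amalgamation,
{\it Canad. J. Math.} {\bf 75} (2023), 1633--1684.
\item{[14]} J.Huang, T.McKenzie and H.-T.Yau, Optimal eigenvalue rigidity of random regular graphs,
arXiv:2405.12161.
\item{[15]} J.Huang and H.-T.Yau, Spectrum of random $d$-regular graphs up to the edge,
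{\it Comm. Pure Appl. Math.} {\bf 77} (2024), 1635--1723.
\item{[16]} A.Nica, Asymptotically free families of random unitaries in symmetric groups,
{\it Pacific J. Math.} {\bf 157} (1993), 295--310.
\item{[17]} A.Nica and R.Speicher, On the multiplication of free $N$-tuples of noncommutative random
variables, {\it Amer. J. Math.} {\bf 118} (1996), 799--837.
\item{[18]} P.von Soosten and S.Warzel, Random characteristics for Wigner matrices,
{\it Electron. Commun. Probab.} {\bf 24} (2019).
\item{[19]} D.Voiculescu, The analogues of entropy and of Fisher's information measure in free
probability theory, I, {\it Commun. Math. Phys.} {\bf 155} (1993), 71--92.
\item{[20]} D.Voiculescu, Analytic subordination consequences of free Markovianity,
{\it Indiana Univ. Math. J.} {\bf 51} (2002), 1161--1166.
\end{description}

\end{document}
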